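\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\link}{link}
\let\epsilon\varepsilon
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{Stanley depth of monomial ideals in five variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Stanley's inequality $\sdepth I\geq\depth I$ holds for all
monomial ideals $I$ of $S=K[x_1,\ldots,x_n]$ if and only if $n\leq 4$. In five
variables there is a Cohen-Macaulay ideal of height $3$ with depth $3$ and
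Stanley depth $2$. For the rings $S/I$ the inequality does hold in five
variables. The known proof of this uses a false statement, and we give a new
one.
\end{abstract}

\maketitle

\section*{Introduction}

Let $S=K[x_1,\ldots,x_n]$ be a polynomial ring over an arbitrary field $K$.
Stanley \cite{St} conjectured that $\sdepth M\geq\depth M$ for every finitely
generated multigraded $S$-module $M$. The two cases studied most are $M=S/I$
and $M=I$, where $I$ is a monomial ideal. For $S/I$ the inequality was obtained
for $n\leq3$ in \cite{A2}, for $n=4$ in \cite{AP} and for $n=5$ in \cite{Po1}.
Then Duval, Goeckner, Klivans and Martin \cite{DGKM} found a counterexample in
$16$ variables. Their example leaves the case $M=I$ open (see \cite{Ka},
\cite{KY}). There the inequality is known, for instance, for $n\leq3$
(\cite{A1}, \cite{HVZ}) and for squarefree ideals with $n\leq5$ \cite{Po2}.

Our main result decides the conjecture for ideals in every number of variables:
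{\em it is true for $n\leq4$ and false for $n\geq5$} (see Theorem \ref{main}).
The counterexample has five variables, depth $3$ and projective dimension $2$.
Each of these three numbers is the least possible (see Lemma \ref{known}). The
same threshold holds for the inequality $\sdepth I>\sdepth S/I$, which was
asked for in \cite{PQ} (see also \cite{He}) and verified for squarefree ideals
with $n\leq7$ in \cite{KY} (see Corollary \ref{strict}). By \cite{Ka}, our
theorem also implies that the Betti poset of an ideal does not determine its
Stanley projective dimension.

The construction starts from five families of parallel lines in the plane. At
each point where five lines meet we may insert a small ideal without losing
the Cohen-Macaulay property (see Lemma \ref{glue}). A Stanley decomposition of
depth $3$ orients every line, with at most one change of direction. For each
way of orienting the lines through a point there is a small ideal which cannot
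be decomposed accordingly (see Proposition \ref{local}). Since there are far
more points than lines, a random choice of the small ideals defeats all
orientations at once. This is an existence proof, and the resulting ideal is
very large. Two ingredients are inspired by \cite{DGKM}: our basic local
obstruction is a depolarization of a relative complex found there, and the
idea of repeating an obstruction many times also comes from that paper.

The local obstruction is a Cohen-Macaulay module of dimension $2$ and Stanley
depth $1$ (see Example \ref{bad}). It contradicts \cite[Theorem 3.3]{Po1}, on
which the proof for $S/I$ in five variables rests. In the last section we prove
that result by a different argument (see Theorem \ref{ring}). We do not know
whether Stanley's inequality holds for $S/I$ when $n=6$.

\section{Stanley decompositions}

For $u\in\NN^n$ and $Z\subset[n]$, the set $u+\NN^Z$ is the {\em orthant} with
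{\em apex} $u$, set of {\em directions} $Z$ and {\em dimension} $|Z|$. Let
$V\subset U$ be monomial ideals and $X(U/V)=\{a:x^a\in U\setminus V\}$. A {\em
Stanley decomposition} of $U/V$ is the same as a partition of $X(U/V)$ into
finitely many orthants. The {\em Stanley depth} $\sdepth U/V$ is the largest
$d$ for which all these orthants can be chosen of dimension $\geq d$.

We also need a truncated version. Let $C=\{0,\ldots,m\}^n$ and $X\subset C$. An
{\em orthant partition} of $X$ is a family of orthants with apexes in $C$ whose
intersections with $C$ form a partition of $X$. Every minimal element of $X$ is
then an apex.

The next lemma collects known arguments (see \cite{Ci} for (1), \cite{Ra} for
the lifting used in (1) and (2), and \cite{KSF} for (3) in the case of ideals).

\begin{Lemma}\label{known}
Let $M=U/V\neq0$ and let $I\neq0$ be a monomial ideal.
\begin{enumerate}
\item If $\depth M\geq1$, then $\sdepth M\geq1$.
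\item If $\depth I\geq2$, then $\sdepth I\geq2$.
\item If $\pd M\leq1$, then $\sdepth M\geq\depth M$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $x_i$ is regular on $M$, then adding the direction $i$ to each orthant of a
Stanley decomposition of $M/x_iM$ gives one of $M$.

(1) Put $M_n=M$, and let $M_{i-1}$ consist of the elements of $M_i$ killed by a
power of $x_i$. Then $x_i$ is regular on $M_i/M_{i-1}$, and $M_0=0$ because
$\depth M\geq1$. Decompose each factor as above.

(2) The module $I/x_nI$ has positive depth. It is a finite direct sum of
shifted quotients of monomial ideals of $K[x_1,\ldots,x_{n-1}]$. Apply (1) to
the summands and add the direction $n$.

(3) We may assume that $M$ is not free. Let $0\to F_1\to F_0\to M\to0$ be a
minimal multigraded resolution. A non-zero term of a non-zero maximal minor
matches the basis elements of $F_1$ with distinct basis elements of $F_0$ of
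smaller multidegree. Hence the multigraded Hilbert series of $M$ is a sum of
Hilbert series of shifted modules $S$ and $S/(x^c)$. These modules decompose
into orthants of dimension $\geq n-1$. The orthants partition $X(M)$, since all
coefficients of the series are $0$ or $1$.
\end{proof}

\begin{Corollary}\label{four}
If $n\leq4$, then $\sdepth I\geq\depth I$ for every monomial ideal $I\neq0$.
\end{Corollary}

\begin{proof}
Either $\depth I\leq2$ or $\pd I\leq1$.
\end{proof}

The following module is a depolarization of the relative complex $Q'$ of
\cite{DGKM}.

\begin{Example}\label{bad}
In $K[s,y,z,t]$ let
\begin{align*}
V&=(st,sz^2,ty^2)=(s,t)\cap(s,y^2)\cap(t,z^2),\\
U&=(sy,y^2,yz,z^2,zt,st)=(s,y^2,z)\cap(y,z^2,t).
\end{align*}
We claim that {\em $X(U/V)\cap\{0,1,2,3\}^4$ has no partition by orthants of
dimension $\geq2$.} Suppose it has one. The monomials $sy$, $zt$, $y^2$, $z^2$
are apexes. Since $sy\cdot t$ and $sy\cdot z^2$ lie in $V$, the orthant of $sy$
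has the directions $s,y$, and so it contains $sy^2$. As $ty^2\in V$, the
orthant of $y^2$ must have the directions $y,z$. By symmetry, so must the
orthant of $z^2$. Both contain $y^2z^2$, a contradiction.

The ideal $V$ is Cohen-Macaulay of height $2$, and the quotient ring by $U$ has
depth $1$. Thus $U/V$ is Cohen-Macaulay of dimension $2$, while
$\sdepth U/V=1$.
\end{Example}

For a monomial ideal $I\neq S$ and $a\in X(S/I)$ consider the simplicial
complex
$$\Delta_a=\{F\subset[n]:\ a+\NN^F\subset X(S/I)\}.$$

\begin{Lemma}\label{taka}
We have $\depth S/I\geq2$ if and only if, for every $a\in X(S/I)$, the complex
$\Delta_a$ is connected and has an edge.
\end{Lemma}

\begin{proof}
Let $b\in\ZZ^n$, $G=\{i:b_i<0\}$ and $a=\max(b,0)$. Takayama's formula
\cite{Ta} says that
$H^i_{\mathfrak m}(S/I)_b\cong\widetilde H^{i-|G|-1}(\link_{\Delta_a}G;K)$ if
$a\in X(S/I)$ and $G\in\Delta_a$, and that this component vanishes otherwise.
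So $H^0_{\mathfrak m}(S/I)=H^1_{\mathfrak m}(S/I)=0$ if and only if each
$\Delta_a$ has a vertex, is connected, and has no isolated vertex.
\end{proof}

\section{Pentagonal systems}

In this section and the next one $n=5$, and the indices of the variables run
through $\ZZ_5=\ZZ/5\ZZ$. An {\em arc} is a set of cyclically consecutive
indices. The empty set and $\ZZ_5$ count as arcs.

Let $C$ be $\NN^5$ or a box $\{0,\ldots,m\}^5$. A {\em pentagonal system} on
$C$ is a family $\mathcal D=(D_j)_{j\in\ZZ_5}$ of downward closed subsets of
$C$ such that
\begin{enumerate}
\item[(P1)] the condition $a\in D_j$ depends only on $a_{j-1},a_j,a_{j+1}$, and
these three coordinates are bounded on $D_j$;
\item[(P2)] $J(a)=\{j:a\in D_j\}$ is an arc for every $a\in C$.
\end{enumerate}
Put $X(\mathcal D)=C\setminus\bigcup_jD_j$. If $C=\NN^5$, then $X(\mathcal D)$
is the set of exponents of a monomial ideal $I(\mathcal D)$.

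\begin{Lemma}\label{cm}
If $I=I(\mathcal D)\neq S$, then $S/I$ is Cohen-Macaulay of dimension $2$.
\end{Lemma}

\begin{proof}
By (P1), $\Delta_a$ is the graph with the edges $\{j+2,j+3\}$, $j\in J(a)$. By
(P2) it is connected. Apply Lemma \ref{taka}.
\end{proof}

We need two kinds of examples. In both we have $D_j=X(S/Q_j)$ for certain ideals
$Q_j$, so the associated ideal is $\bigcap_jQ_j$.

\begin{Example}\label{H}
Fix $j$. Let $Q_j=(x_{j-1},x_j,x_{j+1})^2$ and $Q_i=S$ for $i\neq j$. This
gives a pentagonal system $\mathcal H_j$.
\end{Example}

\begin{Example}\label{G}
Write $v,s,y,z,t$ for $x_0,x_1,x_2,x_3,x_4$ and put
\begin{gather*}
Q_0=(t,v,s),\qquad Q_1=(v,s,y^2),\qquad Q_2=(s,y^2,z),\\
Q_3=(y,z^2,t),\qquad Q_4=(z^2,t,v).
\end{gather*}
Then
\begin{gather*}
Q_0\subset Q_1+Q_4,\qquad Q_1\subset Q_0+Q_2,\qquad Q_4\subset Q_0+Q_3,\\
Q_4+Q_0\subset Q_1+Q_3,\qquad Q_0+Q_1\subset Q_2+Q_4.
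\end{gather*}
Hence any two non-consecutive elements of $J(a)$ are joined by an arc inside
$J(a)$, and we get a pentagonal system $\mathcal G_0$. With $U,V$ as in Example
\ref{bad} we have $Q_4\cap Q_0\cap Q_1=(v)+V$ and $Q_2\cap Q_3=U$. Thus
$$I(\mathcal G_0)=V+vU.$$
Shifting all indices by $w\in\ZZ_5$ gives a system $\mathcal G_w$.
\end{Example}

An orthant with set of directions $Z$ is {\em $k$-ascending} if
$Z\supset\{k+1,k+3\}$, and {\em $k$-descending} if $Z\supset\{k+2,k+4\}$. Let
$B=\{0,\ldots,6\}^5$. A {\em sign table} is a map
$$\epsilon:\ZZ_5\times\{0,\ldots,6\}\to\{+,-\}.$$
An orthant with apex $u\in B$ {\em obeys} $\epsilon$ if, for every $k$, it is
not $k$-descending when $\epsilon(k,u_k)=+$, and it is not $k$-ascending when
$\epsilon(k,u_k)=-$.

\begin{Proposition}\label{local}
For every sign table $\epsilon$ there is a pentagonal system
$\mathcal D^\epsilon$ on $B$ such that $X(\mathcal D^\epsilon)$ has no
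partition by orthants of dimension $\geq3$ which obey $\epsilon$.
\end{Proposition}

\begin{proof}
For each $k$ choose four numbers $c_{k0}<c_{k1}<c_{k2}<c_{k3}$ on which
$\epsilon(k,\cdot)$ takes the same value $\epsilon_k$. Let
$\Gamma=\prod_k\{c_{k0},\ldots,c_{k3}\}\subset B$ and $C=\{0,1,2,3\}^5$. Define
$\rho:B\to C$ by
$$\rho(a)_k=|\{i\in\{1,2,3\}:c_{ki}\leq a_k\}|.$$
This map acts on each coordinate separately, preserves the order, and maps
$\Gamma$ bijectively onto $C$. We take for $\mathcal D^\epsilon$ the inverse
image under $\rho$ of one of the systems $\mathcal H_j$, $\mathcal G_w$. The
choice is made below and depends only on the signs $\epsilon_k$. Clearly
$\mathcal D^\epsilon$ is pentagonal.

Suppose that $X(\mathcal D^\epsilon)$ has a partition as in the statement.
Intersecting it with $\Gamma$ and applying $\rho$, we get an orthant partition
$\Pi$ of the exponents in $C$ of the chosen ideal. Each orthant keeps its
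directions.

Consider an orthant $u+\NN^Z$ of the given partition which meets $\Gamma$. If
$|Z|\geq4$, then it is both $k$-ascending and $k$-descending for some $k$,
which is impossible. So $\ZZ_5\setminus Z$ is a pair, and we can write it as
$\{p,q\}$ with $q-p\in\{1,3\}$. The orthant is then $p$-descending and
$q$-ascending. Since it meets $\Gamma$, its constant coordinates $u_p,u_q$ are
among the chosen numbers. Therefore every orthant of $\Pi$ omits exactly two
directions $p,q$, where
\begin{equation}\label{pair}
q-p\in\{1,3\},\qquad \epsilon_p=-,\qquad \epsilon_q=+.
\end{equation}

{\em Case 1: $\epsilon_{j-1}=\epsilon_j=\epsilon_{j+1}$ for some $j$.} Choose
$\mathcal H_j$. By \eqref{pair}, every orthant of $\Pi$ has at least two of the
directions $j-1,j,j+1$. The six quadratic generators are apexes. Their orthants
thus contain $12$ distinct cubic monomials in $x_{j-1},x_j,x_{j+1}$. But there
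are only $10$ such monomials.

{\em Case 2: no three consecutive signs are equal.} As $5$ is odd, we have
$\epsilon_m=\epsilon_{m+1}$ for some $m$. Then $\epsilon_{m+2}$ and
$\epsilon_{m+4}$ have the opposite sign, and so $\epsilon_{m+3}=\epsilon_m$.
Put $w=m$ if $\epsilon_m=-$, and $w=m+1$ if $\epsilon_m=+$. In both cases $w$
belongs to no pair satisfying \eqref{pair}. Hence every orthant of $\Pi$ has
the direction $w$.

Choose $\mathcal G_w$, whose ideal is $V+vU$ with $v=x_w$. We look at the
monomials in $C$ of $v$-degree $1$. The orthants whose apex has $v$-degree $0$
cover the monomials of $V$ of $v$-degree $0$. Since they have the direction
$w$, in $v$-degree $1$ they cover exactly the monomials of $vV$. Hence the
orthants whose apex has $v$-degree $1$ give a partition of
$X(U/V)\cap\{0,1,2,3\}^4$ by orthants of dimension $2$. This contradicts
Example \ref{bad}.
\end{proof}

\section{Case $n=5$: ideals}

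For $k\in\ZZ_5$ and $P\in\RR^2$ put
$$\nu_k=\Big(\cos\frac{4\pi k}5,\ \sin\frac{4\pi k}5\Big),\qquad
f_k(P)=\langle\nu_k,P\rangle,\qquad f=(f_k)_k.$$
Any two of the numbers $f_k(P)$ determine $P$. Let $\varphi=(1+\sqrt5)/2$ and
$$\ell_j(A)=A_{j-1}+\varphi A_j+A_{j+1}\qquad(A\in\RR^5,\ j\in\ZZ_5).$$

\begin{Lemma}\label{arc}
All $\ell_j(A)$ vanish if and only if $A\in f(\RR^2)$. If
$A\notin f(\RR^2)$, then every set $J$ with
$\{j:\ell_j(A)<0\}\subset J\subset\{j:\ell_j(A)\leq0\}$ is an arc.
\end{Lemma}

\begin{proof}
The map $\ell=(\ell_j)_j$ is circulant with the eigenvalues
$\varphi+2\cos(2\pi m/5)$, $m\in\ZZ_5$. These vanish exactly for $m=\pm2$. So
its kernel is $f(\RR^2)$, and its image is spanned by the vectors $(1)_j$,
$(\cos(2\pi j/5))_j$, $(\sin(2\pi j/5))_j$. In other words, the numbers
$\ell_j(A)$ are the values of an affine function $h$ at the consecutive
vertices of a regular pentagon.

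If $J$ is not an arc, then two diagonals of the pentagon cross at an interior
point, with $h\leq0$ at the ends of one and $h\geq0$ at the ends of the other.
Then $h$ vanishes at the crossing point, hence at all four ends. So $h=0$ and
$A\in f(\RR^2)$.
\end{proof}

Let $N=2^{46}$. For $k=0,\ldots,4$ let $\tau_k$ be the vector of length $N^k$
obtained by turning $\nu_k$ counterclockwise through a right angle. Then
$f_{k+m}(\tau_k)=N^k\sin(4\pi m/5)$. Thus
\begin{equation}\label{signs}
f_k(\tau_k)=0,\qquad f_{k+1}(\tau_k),\,f_{k+3}(\tau_k)>0,\qquad
f_{k+2}(\tau_k),\,f_{k+4}(\tau_k)<0.
\end{equation}
Put
$$\PP=\{c_0\tau_0+\cdots+c_4\tau_4:\ c_k\in[N]\}.$$
These $N^5$ sums are distinct, because $N^k>(N-1)\sum_{i<k}N^i$. A {\em
$k$-row} consists of the $N$ points obtained by fixing all $c_i$ with
$i\neq k$. We order it by increasing $c_k$. There are $N^4$ $k$-rows for each
$k$.

Choose strictly increasing unbounded sequences $\lambda_k:\NN\to\RR$ such that
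$f_k(\PP)\subset\lambda_k(\NN)$. For $a\in\NN^5$ write $a_k=7q_k+r_k$ with
$0\leq r_k\leq6$, and put
$$A(a)=(\lambda_k(q_k))_k\in\RR^5,\qquad r(a)=(r_k)_k\in B.$$
The {\em block} of $P\in\PP$ is $B_P=\{a:A(a)=f(P)\}$. The map $r$ restricts to
a translation of $B_P$ onto $B$, by which we identify the two.

\begin{Lemma}\label{glue}
Let an arbitrary pentagonal system $\mathcal D^P=(D_j^P)_j$ on $B$ be given for
each $P\in\PP$. Then there is a pentagonal system $\mathcal D$ on $\NN^5$ such
that, for all $P\in\PP$,
\begin{enumerate}
\item $X(\mathcal D)\cap B_P=X(\mathcal D^P)$;
\item an orthant which lies in $X(\mathcal D)$ and meets $B_P$ has its apex in
$B_P$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We let $a\in D_j$ if one of the following holds:
\begin{enumerate}
\item[(i)] $\ell_j(A(a))<0$;
\item[(ii)] there is $P\in\PP$ with $f_k(P)=A(a)_k$ for $k=j-1,j,j+1$, and
$r(a)\in D_j^P$.
\end{enumerate}
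In case (ii) the point $P$ is unique and $\ell_j(A(a))=0$. Both conditions
involve only $a_{j-1},a_j,a_{j+1}$. These coordinates are bounded on $D_j$,
since the $\lambda_k$ tend to infinity. Thus (P1) holds.

Let $a\in D_j$ and lower one of these three coordinates by $1$. Either $A(a)$
is unchanged and $r(a)$ decreases, or $\ell_j(A(a))$ decreases strictly and is
then negative. In both cases we stay in $D_j$. So $D_j$ is downward closed.

If $A(a)\notin f(\RR^2)$, then $J(a)$ is an arc by Lemma \ref{arc}. If
$A(a)=f(P)$, then $J(a)$ is empty for $P\notin\PP$, and it equals the arc
$\{j:r(a)\in D_j^P\}$ for $P\in\PP$. This proves (P2) and (1).

Finally, let $u$ be the apex of an orthant as in (2). Then $A(u)\leq f(P)$
componentwise. Since $u\notin D_j$, we have $\ell_j(A(u))\geq0=\ell_j(f(P))$
for all $j$. The three coefficients of each $\ell_j$ are positive, so
$A(u)=f(P)$.
\end{proof}

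A {\em switch function} $\sigma$ assigns a point $\sigma(k,R,r)\in R$ to each
triple formed by an index $k$, a $k$-row $R$ and a number
$r\in\{0,\ldots,6\}$. We call $P\in\PP$ {\em regular} for $\sigma$ if it is not
a value of $\sigma$. A regular point has a sign table $\epsilon_\sigma^P$,
defined as follows. If $R$ is the $k$-row of $P$, then
$$\epsilon_\sigma^P(k,r)=
\begin{cases}
-&\text{if $P$ comes before $\sigma(k,R,r)$,}\\
+&\text{if $P$ comes after $\sigma(k,R,r)$.}
\end{cases}$$

\begin{Lemma}\label{switch}
Let $\mathcal D$ be as in Lemma \ref{glue}. For every Stanley decomposition of
$I(\mathcal D)$ there is a switch function $\sigma$ such that, for each regular
$P$, all orthants with apex in $B_P$ obey $\epsilon_\sigma^P$.
\end{Lemma}

\begin{proof}
Fix $(k,R,r)$. Consider the orthants of the decomposition whose apex $u$ lies
in a block $B_P$ with $P\in R$ and satisfies $r(u)_k=r$. By \eqref{signs}, all
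these apexes have the same $k$-th coordinate.

Suppose that one of them, with apex $u\in B_P$, is $k$-ascending, and that
another, with apex $u'\in B_{P'}$, is $k$-descending, where $P'$ comes after
$P$. By \eqref{signs} we have $u_i<u_i'$ for $i=k+1,k+3$ and $u_i>u_i'$ for
$i=k+2,k+4$. So the componentwise maximum of $u$ and $u'$ lies in both
orthants, which is impossible.

Let $\sigma(k,R,r)$ be the first point of $R$ whose block contains the apex of
a $k$-ascending orthant of our collection, or the last point of $R$ if there is
none. No orthant of the collection is $k$-ascending before this point, and none
is $k$-descending after it.
\end{proof}

\begin{Lemma}\label{count}
One can attach a sign table $\epsilon^P$ to each $P\in\PP$ so that every switch
function $\sigma$ has a regular point $P$ with
$\epsilon_\sigma^P=\epsilon^P$.
\end{Lemma}

\begin{proof}
Choose the $\epsilon^P$ independently and uniformly among the $2^{35}$ sign
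tables. There are $35N^4$ triples $(k,R,r)$. Hence there are $N^{35N^4}$ switch
functions, and each has at least $N^5-35N^4$ regular points. The probability
that the required property fails is at most
$$N^{35N^4}(1-2^{-35})^{N^5-35N^4}\leq
\exp\Big(N^4\big(35\ln N-2^{-35}(N-35)\big)\Big).$$
This is less than $1$, since $35\ln N<1120$ and $2^{-35}(N-35)>2047$.
\end{proof}

\begin{Theorem}\label{main}
Over every field $K$ there is a monomial ideal $I$ in five variables such that
$S/I$ is Cohen-Macaulay of dimension $2$ and
$$\sdepth I=2<3=\depth I.$$
Consequently, Stanley's inequality holds for all monomial ideals of
$K[x_1,\ldots,x_n]$ if and only if $n\leq4$.
\end{Theorem}

\begin{proof}
Take the tables $\epsilon^P$ of Lemma \ref{count}, and let
$\mathcal D^P=\mathcal D^{\epsilon^P}$ be the systems of Proposition
\ref{local}. Let $\mathcal D$ be given by Lemma \ref{glue} and put
$I=I(\mathcal D)$.

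Suppose that $I$ has a Stanley decomposition into orthants of dimension
$\geq3$. Let $\sigma$ be as in Lemma \ref{switch}, and choose a regular point
$P$ with $\epsilon_\sigma^P=\epsilon^P$. By Lemma \ref{glue}, the orthants
which meet $B_P$ have their apexes in $B_P$ and form an orthant partition of
$X(\mathcal D^{\epsilon^P})$. They all obey $\epsilon^P$. This contradicts
Proposition \ref{local}.

Hence $\sdepth I\leq2$, and in particular $I\neq S$. By Lemma \ref{cm}, $S/I$
is Cohen-Macaulay of dimension $2$, so $\depth I=3$. Lemma \ref{known}(2) gives
$\sdepth I=2$.

Adjoining a new variable to the ring raises both the depth and the Stanley
depth by $1$ \cite[Lemma 3.6]{HVZ}. So we get counterexamples for all
$n\geq5$. The case $n\leq4$ is Corollary \ref{four}.
\end{proof}

\section{Case $n=5$: quotient rings}

A multigraded module is {\em clean} if it has a finite filtration whose factors
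are shifted modules $S/\mathfrak p$ with $\mathfrak p$ a minimal prime of the
module. Such a filtration gives a Stanley decomposition.

Let $S/I$ be Cohen-Macaulay of dimension $2$ and $D=X(S/I)$. By Lemma
\ref{taka}, each $\Delta_a$ is a connected graph with at least one edge. For a
pair $e\subset[n]$, a {\em sheet of type $e$} is an orthant $c+\NN^e\subset D$
with $c_i=0$ for $i\in e$. There are finitely many sheets, and they cover $D$.
The edges of $\Delta_a$ are the types of the sheets through $a$. We order the
sheets of a given type by their apexes. Note the following facts.
\begin{enumerate}
\item[(a)] If $a\leq b$, then $\Delta_b\subset\Delta_a$.
\item[(b)] The edges of $\Delta_a$ at the vertex $i$ do not depend on $a_i$.
\item[(c)] If $a_i$ is large, then every edge of $\Delta_a$ contains $i$.
\end{enumerate}

Let $\Sigma$ be a sheet of type $\{i,k\}$. For $a\in\Sigma$, the neighbours of
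$i$ other than $k$ depend only on $a_k$. Their set shrinks as $a_k$ grows, and
it is eventually empty. The same holds with $i$ and $k$ exchanged. We call
$\Sigma$ {\em blocked} if, for some $a\in\Sigma$, the edge $\{i,k\}$ is a
bridge of $\Delta_a$ and neither $i$ nor $k$ is a leaf. In this case there is a
largest point $p\in\Sigma$ at which neither $i$ nor $k$ is a leaf. We call it
the {\em corner} of $\Sigma$. By (a), $\{i,k\}$ is a bridge of $\Delta_p$.
Below, $\mathbf e_i$ denotes the $i$-th unit vector.

\begin{Lemma}\label{sheet}
If $n\leq5$, then some maximal sheet is not blocked.
\end{Lemma}

\begin{proof}
Suppose that all maximal sheets are blocked. Fix an index $i$ which occurs in
the type of some sheet. Among the maximal sheets whose type contains $i$,
choose one, $\Sigma$, whose corner $p$ has the least coordinate $p_i$. Let
$\{i,k\}$ be its type.

We first show that no leaf $l$ of $\Delta_p$ is adjacent to $i$. Otherwise take
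a maximal sheet of type $\{i,l\}$ greater than or equal to the one through $p$,
and let $q$ be its corner. Then $q\geq p$ outside the coordinates $i,l$, and
$q_i\geq p_i$ by the choice of $\Sigma$. The vertex $l$ has a neighbour other
than $i$ in $\Delta_q$. By (a) and (b) the same is true in $\Delta_p$, a
contradiction.

So, after removing the bridge $\{i,k\}$ from $\Delta_p$, the component of $i$
has at least three vertices, and that of $k$ has at least two. Hence $n=5$, the
first component has three vertices $i,l,m$, and the second is an edge
$\{k,h\}$. Let $\Sigma'$ be the sheet of type $\{k,h\}$ through $p$.

This sheet is maximal. Indeed, the edge $\{k,h\}$ is missing at
$p+\mathbf e_i$, because $p$ is the corner of $\Sigma$. At $p+\mathbf e_l$ the
bridge $\{i,k\}$ is missing, because $\Sigma$ is maximal, while the edges at
$l$ survive by (b). By connectedness $\{k,h\}$ is missing there too. The same
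holds at $p+\mathbf e_m$.

Let $q$ be the corner of $\Sigma'$. At $p+\mathbf e_h$ the edge $\{i,k\}$ is
missing, so $k$ is a leaf there and $q_h\leq p_h$. Since $h$ is a leaf at $p$,
we have $q_k<p_k$. Thus $q\leq p$ and $\Delta_q\supset\Delta_p$. Moreover, $h$
has a neighbour among $i,l,m$ in $\Delta_q$. So $\{k,h\}$ lies on a cycle of
$\Delta_q$ and is not a bridge, a contradiction.
\end{proof}

\begin{Proposition}\label{clean}
If $n\leq5$ and $S/I$ is Cohen-Macaulay of dimension $2$, then $S/I$ is clean.
\end{Proposition}

\begin{proof}
We use induction on the number of sheets. Let $\Sigma$ be a maximal sheet which
is not blocked, of type $\{i,k\}$. By maximality, the union of the other sheets
is downward closed. So it equals $X(S/I')$ for a monomial ideal $I'\supset I$.
The graphs of $I'$ arise from those of $I$ by deleting the edge $\{i,k\}$ at
the points of $\Sigma$, together with any vertex which becomes isolated. They
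are connected, as $\Sigma$ is not blocked. Hence $S/I'$ is zero or
Cohen-Macaulay of dimension $2$, and the induction hypothesis applies to it.

The set $X(I'/I)$ consists of those $a\in\Sigma$ at which both $i$ and $k$ are
leaves. This is an orthant with the directions $i,k$. So $I'/I$ is a shift of
$K[x_i,x_k]$, and $S/I$ is clean.
\end{proof}

We can now recover the inequality stated in \cite[Theorem 4.3]{Po1}.

\begin{Theorem}\label{ring}
If $n\leq5$, then $\sdepth S/I\geq\depth S/I$ for every monomial ideal
$I\neq S$.
\end{Theorem}

\begin{proof}
For depth $\leq1$ use Lemma \ref{known}(1). If $\depth S/I\geq3$, then
$\pd S/I\leq2$. The case of a principal ideal is clear. Otherwise, by the
Hilbert-Burch theorem, $I=uI'$ with $u$ a monomial and $I'$ Cohen-Macaulay of
height $2$. Cohen-Macaulay monomial rings of codimension $2$ are clean
\cite{HSY}. Combining decompositions of $(u)/I\cong S/I'$ and $S/(u)$, we get
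$\sdepth S/I\geq n-2$.

Let $\depth S/I=2$. We pass to the $2$-skeleton, as in \cite{HSZ}. Choose $g$
larger than all exponents in the minimal generators of $I$, and put
$L(a)=\{i:a_i\geq g\}$. The points of $X(S/I)$ with $|L(a)|\geq3$ are
partitioned by the orthants $c+\NN^{L(c)}$, where
$c\in X(S/I)\cap\{0,\ldots,g\}^n$ and $|L(c)|\geq3$. The remaining points form
$X(S/I')$ for a monomial ideal $I'$, whose complexes are
$$\Delta'_a=\{F\in\Delta_a:\ |F\cup L(a)|\leq2\}.$$
According as $|L(a)|=0$, $1$ or $2$, this is the $1$-skeleton of $\Delta_a$,
the graph formed by its edges at one vertex, or a single edge. By Lemma
\ref{taka} for $I$, it is always connected and has an edge. So $S/I'$ is
Cohen-Macaulay of dimension $2$, and Proposition \ref{clean} gives
$\sdepth S/I'=2$.
\end{proof}

\begin{Corollary}\label{strict}
The inequality $\sdepth I>\sdepth S/I$ holds for all monomial ideals
$0\neq I\neq S$ if and only if $n\leq4$.
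\end{Corollary}

\begin{proof}
For the ideal of Theorem \ref{main}, both sides equal $2$ by Proposition
\ref{clean}. Equality persists when variables are adjoined.

Let $n\leq4$ and $d=\sdepth S/I$. By Corollary \ref{four} it suffices to show
that $\depth S/I\geq d$. Every associated prime of $S/I$ has dimension $\geq d$
\cite{HVZ}. This settles the case $d\leq1$, and also the case $d=n-1$, in which
$I$ is principal.

There remains the case $n=4$, $d=2$. Fix a decomposition into orthants of
dimension $\geq2$, and let $a\in X(S/I)$. The directions of an orthant which
contains a point $\geq a$ form a face of $\Delta_a$. For each vertex $i$ of
$\Delta_a$, some orthant $O_i$ contains infinitely many points of
$a+\NN\mathbf e_i$. So $\Delta_a$ has an edge and no isolated vertex. If it is
disconnected, then it consists of two disjoint edges, say $\{1,2\}$ and
$\{3,4\}$. The orthants $O_1$ and $O_2$ both have the directions $1,2$ and lie
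in the same plane. Hence they coincide, and so they contain $a$. Likewise
$O_3=O_4$ contains $a$, a contradiction. Now apply Lemma \ref{taka}.
\end{proof}

The bound $n\leq5$ in Proposition \ref{clean} is sharp, contrary to
\cite[Corollary 3.4]{Po1}.

\begin{Example}
Let $n=6$, with indices in $\ZZ/6\ZZ$. Let $X(S/I)$ be the downward closure of
the orthants
$$\mathbf e_2+\mathbf e_3+\NN^{\{1,4\}},\qquad \mathbf e_2+\NN^{\{1,3\}}$$
and of their cyclic shifts. These twelve orthants are the maximal sheets. The
graph $\Delta_0$ is a triangular prism. At $\mathbf e_2+\mathbf e_3$ the graph
is the path $0,3,1,4,2,5$, and at $\mathbf e_1+\mathbf e_2+\mathbf e_3$ it is
the path $0,3,1,4$.

Suppose that $\Delta_a$ has two disjoint edges. Then all $a_i$ are $\leq1$, and
up to a cyclic shift we are in one of the following cases.
\begin{center}
\begin{tabular}{c|c}
edges & the support of $a$ lies in one of\\ \hline
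$\{1,4\},\{0,3\}$ & $\{1,2,3\},\ \{3,4\},\ \{0,1\},\ \{4,5,0\}$\\
$\{1,4\},\{0,2\}$ & $\{1,2\},\ \{0,1\}$\\
$\{1,3\},\{2,4\}$ & $\{2,3\}$\\
$\{1,3\},\{4,0\}$ & $\emptyset$
\end{tabular}
\end{center}
In each case both edges lie in a shift of one of the three graphs above, and
this shift is contained in $\Delta_a$. So all $\Delta_a$ are connected, and
$S/I$ is Cohen-Macaulay of dimension $2$.

The two paths show that every maximal sheet is blocked. The first submodule in
a clean filtration would remove one maximal sheet and leave a Cohen-Macaulay
ring of dimension $2$, which Lemma \ref{taka} forbids. Thus $S/I$ is not clean.
\end{Example}

\end{document}
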